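\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\rH}{\mathring{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\sech}{sech}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Large traveling waves for the one-phase Muskat problem]{Large traveling waves for the one-phase Muskat problem: existence, uniqueness, and stability}
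\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the one-phase Muskat problem over a flat bed, without surface tension, forced by a traveling surface pressure of arbitrary size. For a two-dimensional fluid we determine all traveling waves whose surface is a graph. On the line, every pressure and every nonzero speed produce exactly one wave. In the periodic case a wave exists if and only if the mean depth exceeds an explicit threshold, and it is then unique. In every dimension we show that a periodic wave is exponentially stable, with the parabolic gain of half a derivative, if and only if it satisfies the Rayleigh--Taylor condition. Finally, we show that uniqueness fails for fluids of dimension three and higher.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns waves driven by a moving pressure on the surface of a fluid layer in a porous medium. The fluid fills the region
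\[
\Omega_\eta=\{(x,y)\in\Gamma\times\R : -b<y<\eta(x)\},
\]
where $b>0$ and the cross-section $\Gamma$ is either $\T^d=\R^d/(2\pi\Z)^d$ or $\R$ (in which case $d=1$). We write $\Sigma_\eta$ for the graph of $\eta$ and $N=(-\nabla\eta,1)$. A pressure $\varphi(x-\gamma te_1)$ acts on the surface. By Darcy's law the velocity is $-\nabla q$, where $q$ is the pressure minus its hydrostatic part. In the frame moving with speed $\gamma$,
\begin{equation}\label{system}
\begin{cases}
\Delta q=0&\text{in }\Omega_\eta,\\
q=\eta+\varphi,\quad \p_t\eta=\gamma\p_1\eta-N\cdot\nabla q&\text{on }\Sigma_\eta,\\
\p_yq=0&\text{on }\{y=-b\}.
\end{cases}
\end{equation}
Let $G(\eta)$ be the Dirichlet--Neumann operator, which maps $q|_{\Sigma_\eta}$ to $N\cdot\nabla q|_{\Sigma_\eta}$. Then \eqref{system} becomes
\begin{equation}\label{muskat}
\p_t\eta=\gamma\p_1\eta-G(\eta)(\eta+\varphi).
\end{equation}
A \emph{wave} is a time-independent solution of \eqref{muskat} with $\inf\eta>-b$ and $\eta\in H^s(\Gamma)$ for some $s>1+d/2$. A periodic wave is \emph{normalized} if it has mean zero, so that $b$ is its mean depth. We write $\|\cdot\|_s$ for the $H^s$ norm and $\rH^s$ for the mean-zero subspace of $H^s(\T^d)$.

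Nguyen and Tice \cite{NT} constructed locally unique waves for small data in every dimension, and proved that the small periodic waves generated by a pressure are asymptotically stable. Three later works treat large periodic waves. With surface tension, Nguyen \cite{Ng} obtained them by global continuation. Without it, Brownfield and Nguyen \cite{BN} constructed waves of small speed near the stationary solution $\eta=-\varphi$, and proved stability when $\eta+\varphi$ is small; see \cite{BaN} for related results on Stokes and Navier--Stokes flow. For $d=1$ and arbitrary speed, Nguyen and Stevenson \cite{NS} used a conformal formulation and a hidden ellipticity to construct a connected set of solutions of fixed conformal depth. Along this set at least one of three quantities is unbounded: the amplitude of the forcing, a norm of the conformal parametrization, or its distortion. Which alternative occurs, and whether the waves overturn, is left open there.

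Our first result settles existence and uniqueness for $d=1$. For $\varphi$ on $\T$ and $\gamma\ge0$ set
\begin{equation}\label{bstar}
b_*(\gamma,\varphi)=\frac1{2\pi}\int_0^{2\pi}\sup_{r\ge0}\big[\varphi(x-r)-\varphi(x)-\gamma r\big]\,dx,
\end{equation}
and for $\gamma<0$ set $b_*(\gamma,\varphi)=b_*(-\gamma,\varphi(-\,\cdot))$.

\begin{thm}[Proved in Sections \ref{sec:exist} and \ref{sec:dependence}]\label{thm:planar}
Let $d=1$, $b>0$, $s>3/2$ and $\varphi\in H^s(\Gamma)$.
\begin{enumerate}
\item If $\Gamma=\R$ and $\gamma\ne0$, there is exactly one wave. It belongs to $H^s(\R)$.
\item If $\Gamma=\T$ and $\gamma\in\R$, a normalized wave exists if and only if $b>b_*(\gamma,\varphi)$. It is unique, belongs to $H^s(\T)$, and satisfies $\min(\eta+b)\le b-b_*(\gamma,\varphi)$.
\item If $\Gamma=\T$, the map $(\gamma,\varphi)\mapsto\eta$ is real analytic from the open subset $\{\gamma\neq0,\ b_*(\gamma,\varphi)<b\}$ of $\R\times H^s$ to $\rH^s$.
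\end{enumerate}
\end{thm}

We make three comments.
\begin{enumerate}
\item Nothing is assumed small, and uniqueness holds among all waves. We know of no earlier construction of large waves on $\R$ for this problem.
\item The number $b_*$ is the mean depth of the puddles that the tilted landscape $\varphi(x)+\gamma x$ can hold. It vanishes exactly when the landscape is monotone. For nonconstant $\varphi$, the function $\kappa\mapsto b_*(\gamma,\kappa\varphi)$ is convex and tends to infinity as $|\kappa|\to\infty$. So at fixed mass the waves exist for a bounded open interval of amplitudes $\kappa$, and at its endpoints the surface reaches the bed.
\item If one fixes the conformal depth instead, as in \cite{NS}, there is a wave for every amplitude (Proposition \ref{prop:fixedh}). Its norm and distortion stay bounded as long as the amplitude does (Proposition \ref{prop:apriori}), and overturning is impossible (Section \ref{sec:linear}).
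\end{enumerate}

The proof uses the Zhukovsky function, a classical device of groundwater theory \cite{PK}. It maps the free surface of any wave onto one fixed curve, the graph of $\varphi(x)+\gamma x$. Two waves can then be compared by the argument principle, although \eqref{muskat} has no evident comparison principle. The same function confines the derivative of the conformal map to a sector. This gives a priori bounds, in the spirit of the theory of nonlinear Riemann--Hilbert problems \cite{We}.

We turn to stability, on $\T^d$ for any $d\ge1$. Call a normalized wave $\eta_*$ \emph{stable in $H^s$} if there are $\delta,c,C>0$ such that each $\eta_0\in\rH^s$ with $\|\eta_0-\eta_*\|_s<\delta$ is the initial value of a solution $\eta\in C([0,\infty);\rH^s)$ of \eqref{muskat} satisfying
\begin{equation}\label{stable}
\sup_{t\ge0}e^{ct}\|\eta(t)-\eta_*\|_s+\Big(\int_0^\infty\|\eta(t)-\eta_*\|_{s+1/2}^2\,dt\Big)^{1/2}\le C\|\eta_0-\eta_*\|_s.
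\end{equation}
Up to the constant $C$, this is the conclusion of \cite[Theorem 1.2]{NT}. The Rayleigh--Taylor coefficient of a wave is the function
\[
a=1-\p_yq|_{\Sigma_\eta}.
\]

\begin{thm}[Proved in Section \ref{sec:stability}]\label{thm:stability}
Let $d\ge1$, $s>1+d/2$, $\gamma\in\R$ and $\varphi\in H^{s+1/2}(\T^d)$.
\begin{enumerate}
\item A normalized wave $\eta_*\in H^{s+1/2}(\T^d)$ is stable in $H^s$ if and only if $\min a>0$. In that case the solution in \eqref{stable} is unique in $C_{\rm loc}H^s\cap L^2_{\rm loc}H^{s+1/2}$.
\item At most one normalized wave satisfies $\min a\ge0$.
\end{enumerate}
\end{thm}

The waves shown to be stable in \cite{NT,BN} have $a$ close to $1$. Both cases of the criterion occur: every smooth profile with $\p_1\eta\not\equiv0$ is a wave at every speed for a suitable pressure, and it is stable exactly for a bounded interval of speeds (Corollary \ref{cor:speeds}). The main point of the proof is that Kato's inequality excludes unstable eigenvalues of the linearized operator whenever $a>0$, however large the wave is.

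It is natural to ask whether the uniqueness in Theorem \ref{thm:planar} holds in all dimensions. It does not.

\begin{thm}[Proved in Section \ref{sec:nonunique}]\label{thm:nonunique}
Let $d\ge2$ and $s>1+d/2$. There exist $b>0$, $\gamma\ne0$ and a real analytic $\varphi$ on $\T^d$ for which there is a nonconstant continuous curve of normalized waves in $H^s(\T^d)$.
\end{thm}

These waves bifurcate from an oblique planar wave and break a translation symmetry of the pressure. The linearized operator is not elliptic there. We recover ellipticity by working with functions that are analytic in one variable, with a radius of analyticity that depends on the other.

Two limitations should be stated. We do not decide existence for large data when $d\ge2$. Also, as in \cite{Ng,BN} and \cite[Theorem 1.2]{NT}, the forcing is a pressure independent of $y$, whereas the existence theorems of \cite{NT,NS} allow bulk forces and $y$-dependent pressures. Some restriction is needed for uniqueness: if the pressure equals $-y$ near $y=0$, then every small profile is stationary.

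\section{Problem reformulations}\label{sec:reform}

In Sections \ref{sec:reform}--\ref{sec:nonlinear} we take $d=1$ and $\gamma>0$. Negative speeds follow by reflection in $x$. Periodic functions are viewed as functions on $\R$. We set $z=x+iy$ and
\[
F(x)=\varphi(x)+\gamma x.
\]

\subsection{The Zhukovsky function}

Let $\eta$ be a wave and $\Phi=q+\gamma x$. By elliptic regularity $q\in C^{1,\mu}(\overline{\Omega_\eta})$ for some $\mu>0$, and $q,\nabla q\to0$ at infinity if $\Gamma=\R$. The normal derivative of $\Phi$ vanishes on both boundary curves. Hence $\Phi$ has a harmonic conjugate $\Psi$ that equals $0$ on $\Sigma_\eta$ and a constant $-\gamma h$ on the bed. We call $h$ the \emph{conformal depth}. The Zhukovsky function is
\[
U=\Phi+i\Psi+iz=(\Phi-y)+i(\Psi+x).
\]

\begin{lem}\label{lem:zhukovsky}
We have $h>0$ and $\inf\Phi_x>0$. The function $U$ is a $C^1$ diffeomorphism of $\overline{\Omega_\eta}$ onto a region
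\[
\{w\in\C: F(\im w)\le\re w\le F_\eta(\im w)\},
\]
where $F_\eta>F$ is continuous, and $U(x+i\eta(x))=F(x)+ix$. If $\Gamma=\T$, then $U(z+2\pi)=U(z)+2\pi(\gamma+i)$. If $\Gamma=\R$, then $h=b$ and $U(z)-(\gamma+i)z\to0$ at infinity.
\end{lem}

\begin{proof}
If $h\le0$, the bounded harmonic function $\Psi$ is maximal on the bed, so $\Phi_x=\Psi_y\le0$ there. This is impossible, because on the bed $\Phi_x$ has mean or limit $\gamma$. Thus $h>0$. Hopf's lemma, which is valid in $C^{1,\mu}$ domains \cite{AN}, gives $\Psi_y>0$ on both boundary curves. Since $\Psi_y$ is periodic or tends to $\gamma$, the maximum principle gives $\inf\Psi_y>0$.

It follows that the level curves of $\Psi$ are graphs over the $x$-axis and that $\Phi$ increases along them. So $\zeta=(\Phi+i\Psi)/\gamma$ is a diffeomorphism onto the strip $-h\le\im\zeta\le0$. On this convex set $\im(dU/d\zeta)=\gamma\Phi_x/|\nabla\Phi|^2$ is bounded below by a positive constant. Hence $U$ is bi-Lipschitz and maps the two edges to graphs over the imaginary axis. The condition $q=\eta+\varphi$ identifies the image of the surface, and orientation determines the side on which the region lies. The periodicity is clear. If $\Gamma=\R$, then $\Psi=-\int_y^{\eta}\Phi_x\,dy'=\gamma y+o(1)$, which gives the last statement.
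\end{proof}

\subsection{The conformal equation}

For $h>0$ let $T_h$ be the Fourier multiplier with symbol $-i\tanh(h\xi)$. It is real and skew-adjoint. For a real function $u(\alpha)$, let $\cE_hu(\alpha+i\beta)$ be obtained by applying the multiplier $e^{-\xi(\beta+h)}/\cosh(h\xi)$. Then $\cE_hu$ is holomorphic in $\zeta=\alpha+i\beta$ for $-2h<\beta<0$, is real on $\beta=-h$, and equals $u-iT_hu$ on $\beta=0$. We consider the equation
\begin{equation}\label{conf}
(\gamma-T_h)u+\varphi(\alpha+u)=0,
\end{equation}
with $h=b$ if $\Gamma=\R$. Write $x(\alpha)=\alpha+u(\alpha)$ and $X=1+u'$. We call $u$ \emph{admissible} if $\inf X>0$ and $u\in H^r(\Gamma)$ for some $r>3/2$. Differentiating \eqref{conf} gives
\begin{equation}\label{confX}
F'(x(\alpha))X-T_hX=\gamma.
\end{equation}

\begin{lem}\label{lem:towave}
An admissible solution $u\in H^s$ of \eqref{conf} defines a wave $\eta\in H^s$ of conformal depth $h$ by $\eta(x(\alpha))=h-b-T_hu(\alpha)$.
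\end{lem}

\begin{proof}
Put $z(\zeta)=\zeta+i(h-b)+\cE_hu(\zeta)$. The function $\re z'$ is bounded, harmonic, even about $\beta=-h$, and equal to $X$ on $\beta=0$. So $\re z'\ge\inf X$. Thus $z$ is bi-Lipschitz on the strip $-h\le\beta\le0$, and $\eta+b\ge h\inf X$. The edges go to the bed and to $\Sigma_\eta$, so the image is $\overline{\Omega_\eta}$. We have $\eta\in H^s$ by (A1) of the appendix.

The function $q=\gamma\re\zeta(z)-\gamma x+h-b$ is harmonic and has finite energy. It satisfies $q_y=0$ on the bed and $N\cdot\nabla q=\gamma\eta'$ on $\Sigma_\eta$. Its value on $\Sigma_\eta$ is $h-b-\gamma u$, which equals $\eta+\varphi$ by \eqref{conf}.
\end{proof}

\section{Linear analysis for the planar problem}\label{sec:linear}

\begin{lem}\label{lem:sign}
Let $D$ and $f$ be as in Lemma \ref{lem:omit}. Suppose that $f$ is real on one boundary curve, and that $|\im f-c|\le M|\re f|$ on the other, for some constants $c,M$. Then $\re f$ does not change sign in $\overline D$.
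\end{lem}

\begin{proof}
The sets $\R$ and $\{|\im w-c|\le M|\re w|\}$ are star-shaped, and their union has no interior point on $i\R$. By Lemma \ref{lem:omit}, either $f$ is constant or $\re f\neq0$ in $D$.
\end{proof}

Suppose that $m$ is bounded and real, and that $g$ is H\"older and periodic, or is a constant plus a function in $H^1(\R)$. If $mg-T_hg=c$ is constant, then $\cE_hg=ic+(1-im)g$ on $\beta=0$. Lemma \ref{lem:sign} therefore gives
\begin{equation}\label{sign}
mg-T_hg\ \text{constant}\quad\Longrightarrow\quad g\ \text{does not change sign}.
\end{equation}
In particular, by \eqref{confX}, every periodic $C^{1,\mu}$ solution of \eqref{conf} has $X\ge0$. So such a surface cannot overturn.

\begin{prop}\label{prop:iso}
Let $\varphi\in H^\infty$, let $u\in H^\infty$ be an admissible solution of \eqref{conf}, and put $m=F'(x(\alpha))$. Then $m-T_h$ is an isomorphism of $H^2(\Gamma)$.
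\end{prop}

\begin{proof}
We first show that $m-T_h$ has index zero for every real $m\in\gamma+H^\infty$. Put $S=\sech(hD)$. The operators $[m,T_h]$ and $S\circ(m-\gamma)$ are compact on $L^2$, and
\begin{gather*}
\|mg\|_0^2+\|T_hg\|_0^2=\|(m-T_h)g\|_0^2+([m,T_h]g,g),\\
\|g\|_0^2=\|T_hg\|_0^2+\|Sg\|_0^2,\qquad \gamma Sg=S(mg)-S((m-\gamma)g).
\end{gather*}
So if $g_j\rightharpoonup0$ and $(m-T_h)g_j\to0$ in $L^2$, then $g_j\to0$ in $L^2$. The same holds in $H^2$, because $[\p^2,m]:H^2\to L^2$ is compact. Thus $m-T_h$ is semi-Fredholm. The homotopy $\gamma+t(m-\gamma)$ joins it, through such operators, to the invertible multiplier $\gamma-T_h$.

Now suppose $(m-T_h)g=0$. By \eqref{confX} and \eqref{sign}, $g-\tau X$ does not change sign for any $\tau\in\R$. Hence $g/X$ is a constant $\tau$. Then \eqref{confX} gives $\tau\gamma=0$, so $g=0$.
\end{proof}

\section{Nonlinear analysis for the planar problem}\label{sec:nonlinear}

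\subsection{Comparison of waves}

\begin{prop}\label{prop:order}
Let $\eta_1,\eta_2$ be waves with the same $b,\gamma,\varphi$, not necessarily normalized. Then $\eta_1-\eta_2$ does not change sign. If their conformal depths $h_1,h_2$ agree, then $\eta_1=\eta_2$.
\end{prop}

\begin{proof}
Let $z_j=x_j+iy_j$ be the inverse of the Zhukovsky function $U_j$. On
\[
D=\{F(\im w)<\re w<\min(F_{\eta_1},F_{\eta_2})(\im w)\}
\]
consider $f=z_1-z_2$. By Lemma \ref{lem:zhukovsky}, $f$ is periodic or tends to zero at both ends. Regard $\Psi_j$ as a function of $w$. Since $x_j=\im w-\Psi_j$,
\[
f=(\Psi_2-\Psi_1)+i(y_1-y_2).
\]
On the left boundary curve, $f(F(x)+ix)=i(\eta_1-\eta_2)(x)$ lies in $K_1=i\R$.

Put $c=\gamma(h_1-h_2)$ and consider a point of the right boundary curve. If it comes from both beds, then $f=c$. If it comes from the first bed only, then $y_1=-b<y_2$, $\Psi_1=-\gamma h_1$ and $\Psi_2>-\gamma h_2$. In that case $\im f<0$ and $\re f>c$. If it comes from the second bed only, both inequalities are reversed. So on this curve $f$ takes values in the star-shaped set
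\[
K_2=\{c\}\cup\{w:(\re w-c)\im w<0\}.
\]
The set $K_1\cup K_2$ has no interior point on $\R$. By Lemma \ref{lem:omit}, $\im f$ does not change sign. This proves the first claim.

If $c=0$, then $K_1\cup K_2$ has no interior point on $i\R$ either, so $\re f$ does not change sign. It vanishes on the left curve, so its normal derivative has one sign there. By the Cauchy--Riemann equations, $\eta_1-\eta_2$ is monotone. Being periodic or decaying, it is constant. Then $f$ is constant on the left curve, and hence in $D$. Its value lies in $K_1\cap K_2=\{0\}$.
\end{proof}

\subsection{A priori estimates}

\begin{prop}\label{prop:apriori}
Let $s>3/2$, $\|\varphi\|_s\le R$ and $R^{-1}\le h\le R$. Every admissible solution of \eqref{conf} belongs to $H^s$ and satisfies
\[
\|u\|_s+\|1/X\|_{L^\infty}\le C(s,\gamma,R).
\]
\end{prop}

\begin{proof}
Let $z(\zeta)$ be as in Lemma \ref{lem:towave} and put $Z=\gamma+iz'$. Then $\im Z=\re z'>0$. By \eqref{confX},
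\begin{equation}\label{Zboundary}
Z=(F'(x)+i)X\ \text{ on }\beta=0,\qquad \re Z=\gamma\ \text{ on }\beta=-h.
\end{equation}

\emph{Step 1: the middle line.} On $\beta=-h/2$, the function $\cE_hu$ is obtained from $-\varphi\circ x$ by the multiplier
\[
\frac{e^{-h\xi/2}}{\cosh(h\xi)\,(\gamma+i\tanh(h\xi))},
\]
which is a Schwartz function. Hence $|\cE_hu|+|z'|\le C$ on this line. It follows that $\re z'$ has average at least $1/2$ on each of its segments of a fixed large length. Harnack's inequality in $-2h<\beta<0$ then gives $\re z'\ge1/C$ on the line. Thus $|\log Z|\le C$ on $\beta=-h/2$.

\emph{Step 2: pointwise bounds.} Let $M=\sup|F'|$. By \eqref{Zboundary} and the maximum principle, $\re Z+M\im Z\ge0$ for $-h\le\beta\le0$. So $0<\arg Z<\kappa\pi$ for some $\kappa=\kappa(M)<1$, and $Z^{1/\kappa}$ takes values in the upper half-plane. The Schwarz--Pick lemma, in discs of radius $h/2$ centered on the middle line, gives
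\[
|Z(\alpha+i\beta)|\le C|\beta|^{-\kappa},\qquad -h/2\le\beta<0.
\]
Integrating $z'$, we get $|x(\alpha)-x(\alpha')|\le C|\alpha-\alpha'|^{1-\kappa}$ for $|\alpha-\alpha'|\le1$.

The function $\varphi'$ is H\"older. So the boundary value $\arccot F'(x(\alpha))$ of the bounded harmonic function $\arg Z$ is bounded in $C^\nu$ for some $\nu>0$. Therefore $|(\log Z)'|=|\nabla\arg Z|\le C|\beta|^{\nu-1}$ for $-h/2\le\beta<0$. Integrating upward from the middle line gives $|\log Z|\le C$ for $-h/2\le\beta\le0$. By \eqref{Zboundary}, $C^{-1}\le X\le C$.

\emph{Step 3: Sobolev bounds.} The map $x(\alpha)$ is now uniformly bi-Lipschitz, so \eqref{conf} gives $\|u\|_1\le C$. Put $g=\log Z-\log(\gamma+i)$. For $-h/2\le\beta\le0$ we have $|g|\le C|z'-1|$, so $g$ is bounded in $L^2$ on these horizontal lines. Its traces $g_0$ on $\beta=0$ and $g_1$ on $\beta=-h/2$ satisfy $\hat g_0(\xi)=e^{-h\xi/2}\hat g_1(\xi)$. Thus the part of $g_0$ with frequencies $\xi\ge0$ is bounded in every Sobolev space. The identity $g_0=\bar g_0+2i\im g_0$ controls the remaining part, and $\|g_0\|_\rho\le C(1+\|\im g_0\|_\rho)$. Now
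\[
\im g_0=\arccot(\gamma+\varphi'\circ x)-\arccot\gamma,\qquad u'=\im\big((\gamma+i)(e^{g_0}-1)\big).
\]
Moser's estimate therefore gives
\[
\|u'\|_\rho\le C(1+\|\varphi'\circ x\|_\rho),\qquad0\le\rho\le s-1.
\]
By (A1) the right side is bounded for $\rho=\min(1,s-1)>1/2$. Again by (A1), a bound for one $\rho>1/2$ yields a bound for $\min(\rho+1,s-1)$. We reach $\rho=s-1$ in finitely many steps.
\end{proof}

\subsection{Proof of existence and uniqueness}\label{sec:exist}

\begin{prop}\label{prop:fixedh}
Let $s>3/2$, $\varphi\in H^s(\Gamma)$ and $h>0$, with $h=b$ if $\Gamma=\R$. There is exactly one wave of conformal depth $h$. It comes from an admissible solution $u\in H^s$ of \eqref{conf}.
\end{prop}

\begin{proof}
Uniqueness is Proposition \ref{prop:order}. For existence, first let $\varphi\in H^\infty$. Consider the set of $t\in[0,1]$ for which \eqref{conf} with pressure $t\varphi$ has an admissible solution. It contains $0$. By Proposition \ref{prop:apriori} such solutions lie in $H^\infty$. The set is open by (A1), Proposition \ref{prop:iso} and the implicit function theorem in $H^2$. It is closed because the bounds of Proposition \ref{prop:apriori} allow us to pass to a limit, weakly in $H^2$ and locally in $C^1$. So it contains $1$.

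For general $\varphi$, approximate in $H^s$ and pass to the limit in the same way. Lemma \ref{lem:towave} then provides the wave.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}, items (1) and (2)]
On $\R$ every wave has $h=b$, so item (1) is Proposition \ref{prop:fixedh}. Let $\Gamma=\T$. If $\gamma=0$, then $\eta+\varphi$ must be constant, and the claims follow because $b_*$ is the maximum of $\varphi$ minus its mean.

Let $\gamma>0$. Uniqueness follows from Proposition \ref{prop:order}, since ordered functions with equal means coincide. Put $F^*(x)=\sup_{x'\le x}F(x')$, so that $b_*$ is the mean of $F^*-F$. For any wave,
\[
(\eta+F)'=\frac{d}{dx}\Phi(x,\eta(x))=(1+\eta'^2)\Phi_x>0.
\]
Hence $\eta(x)+b+F(x)\ge\min(\eta+b)+F^*(x)$. Averaging gives $b\ge\min(\eta+b)+b_*$ for a normalized wave. In particular $b>b_*$ is necessary.

For sufficiency, let $M(h)$ be the mean of $\eta+b$ for the wave of conformal depth $h$. Propositions \ref{prop:apriori} and \ref{prop:fixedh} show that $M$ is continuous, by compactness and uniqueness. The depth at $x(\alpha)$ is $\ell(\alpha)=h-T_hu>0$. Since $T_h\p_\alpha$ is a nonnegative operator,
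\[
M(h)=\frac1{2\pi}\int_0^{2\pi}\ell X\,d\alpha=h+\frac1{2\pi}\int_0^{2\pi}u\,T_hu'\,d\alpha\ge h.
\]
It remains to show that $M(h)\to b_*$ as $h\to0$. Fix $\alpha_0$ and put $E=\ell(\alpha_0)-(F^*-F)(x(\alpha_0))$, which is positive by the above. Equation \eqref{conf} says that $\ell(\alpha)+F(x(\alpha))=\gamma\alpha+h$. So $\ell(\alpha_0-r)\ge E-\gamma r$ for $r\ge0$, and
\[
2\pi h=\int_0^{2\pi}\ell(\alpha_0-r)\,dr\ge\int_0^{2\pi}(E-\gamma r)_+\,dr.
\]
Thus $E\to0$ as $h\to0$, uniformly in $\alpha_0$, and $M(h)\to b_*$. If $b>b_*$, some $h$ therefore has $M(h)=b$, and the corresponding wave is normalized.
\end{proof}

\section{Analysis of the Dirichlet--Neumann operator}\label{sec:DN}

From now on $\Gamma=\T^d$ and $s>1+d/2$.

\subsection{Analyticity and linearization}

Analyticity and tame estimates for $G$ are well known; see \cite{La}. We include a proof of the form we need, because Section \ref{sec:nonunique} reuses it.

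\begin{prop}\label{prop:DN}
Let $\eta_*\in H^s$ with $\eta_*>-b$. For some $r>0$, the map $(\eta,\psi)\mapsto G(\eta)\psi$ extends holomorphically from $\{\|\eta-\eta_*\|_s<r\}\times H^s$ to $H^{s-1}$. If $\eta_*\in H^{s+1/2}$, then $r$ can be chosen so that the map is also holomorphic from the $H^{s+1/2}$ elements of this set to $H^{s-1/2}$, with
\begin{equation}\label{tameG}
\|G(\eta)\psi\|_{s-1/2}\lesssim\|\psi\|_{s+1/2}+\|\eta-\eta_*\|_{s+1/2}\|\psi\|_s.
\end{equation}
\end{prop}

\begin{proof}
Choose a smooth $\eta_\flat$ close to $\eta_*$ in $H^s$. On $\T^d\times(-1,0)$, with vertical variable $\theta$, set
\[
\varrho=\eta_\flat+\theta(\eta_\flat+b)+(1+\theta)e^{\theta|D|}(\eta-\eta_\flat),\qquad
\cA=\begin{pmatrix}\varrho_\theta I&-\nabla_x\varrho\\-\nabla_x\varrho^T&(1+|\nabla_x\varrho|^2)/\varrho_\theta\end{pmatrix}.
\]
For $\eta$ near $\eta_*$ we have $\varrho_\theta>0$. The harmonic extension of $\psi$, evaluated at $(x,\varrho)$, is the solution $v$ of $\di(\cA\nabla v)=0$ with $v=\psi$ on top and zero conormal derivative on the bottom. The function $G(\eta)\psi$ is the top trace of the last component of $\cA\nabla v$.

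Let $\cA_*$ be the matrix for $\eta_*$, and let $\cS$ be its solution operator from (A2). Then
\begin{equation}\label{neumann}
\nabla v=\sum_{j\ge0}\big(-\cS(\cA-\cA_*)\big)^j(1-\cS\cA_*)\nabla e^{\theta|D|}\psi.
\end{equation}
Since $s-1/2>(d+1)/2$, the space $H^{s-1/2}$ on the strip is an algebra, and
\[
\|fg\|_s\lesssim\|f\|_{s-1/2}\|g\|_s+\|f\|_s\|g\|_{s-1/2}.
\]
Expanding $1/\varrho_\theta$ in a geometric series shows that $\cA$ is holomorphic in $\eta$, with $\|\cA-\cA_*\|_\rho\lesssim\|\eta-\eta_*\|_{\rho+1/2}$. Here $\rho=s-1/2$, and also $\rho=s$ if $\eta_*\in H^{s+1/2}$. The $j$th term of \eqref{neumann} is then at most $C(Cr)^j\|\psi\|_s$ in $H^{s-1/2}$. In the second case its $H^s$ norm is at most
\[
C(Cr)^j\|\psi\|_{s+1/2}+Cj(Cr)^{j-1}\|\eta-\eta_*\|_{s+1/2}\|\psi\|_s.
\]
For small $r$ we can sum the series, multiply by $\cA$ and take traces.
\end{proof}

The shape derivative formula \cite[Chapter 3]{La} states that the derivative of $G(\eta)\psi$ in $\eta$ is $f\mapsto-G(\eta)(Bf)-\di(Vf)$, where $(V,B)$ is the trace on $\Sigma_\eta$ of the gradient of the harmonic extension of $\psi$. So the derivative of the right side of \eqref{muskat} at $\eta_*$ is
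\begin{equation}\label{L}
Lf=-G(\eta_*)(af)+\di(Wf),\qquad W=\gamma e_1+\nabla_xq|_{\Sigma_{\eta_*}}.
\end{equation}
For smooth $(\eta_*,\varphi)$, this is a classical pseudodifferential operator with principal symbol
\begin{equation}\label{symbol}
p(x,\xi)=-a\sqrt{(1+|\nabla\eta_*|^2)|\xi|^2-(\xi\cdot\nabla\eta_*)^2}+iW\cdot\xi.
\end{equation}
The square root is at least $|\xi|$. For $(\eta_*,\varphi)\in H^\rho\times H^\rho$ with $\rho>1+d/2$, we approximate by smooth pairs, which need not be waves. By Proposition \ref{prop:DN} the resulting operators converge to $L$ in the norm of maps $H^\rho\to H^{\rho-1}$, and their symbols converge to $p$ uniformly on $|\xi|=1$. We call them \emph{smooth approximants} of $L$.

\begin{cor}\label{cor:remainder}
Let $\varphi\in H^{s+1/2}$ and let $\eta_*\in H^{s+1/2}$ be a wave. Write the right side of \eqref{muskat} at $\eta_*+f$ as $Lf+R(f)$. Then $R(0)=0$, and for $f_1,f_2$ small in $H^s$,
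\begin{equation}\label{remainder}
\begin{aligned}
\|R(f_1)-R(f_2)\|_{s-1/2}&\lesssim(\|f_1\|_s+\|f_2\|_s)\|f_1-f_2\|_{s+1/2}\\
&\quad+(\|f_1\|_{s+1/2}+\|f_2\|_{s+1/2})\|f_1-f_2\|_s.
\end{aligned}
\end{equation}
\end{cor}

\begin{proof}
By \eqref{tameG}, $\|R(f)\|_{s-1/2}\lesssim1+\|f\|_{s+1/2}$ for $\|f\|_s<r$. Let $\|f\|_s<r/2$. Apply Cauchy's estimate to $R(f+\mu_1g_1+\mu_2g_2)$ on the bidisc $|\mu_j|\le r/(4\|g_j\|_s)$. This gives
\[
\|D^2R(f)[g_1,g_2]\|_{s-1/2}\lesssim\|g_1\|_s\|g_2\|_{s+1/2}+\|g_1\|_{s+1/2}\|g_2\|_s+\|f\|_{s+1/2}\|g_1\|_s\|g_2\|_s.
\]
Integrate twice, using $DR(0)=0$.
\end{proof}

\subsection{Dependence on the data}\label{sec:dependence}

\begin{proof}[Proof of Theorem \ref{thm:planar}, item (3)]
Let $d=1$ and $\gamma>0$. By Proposition \ref{prop:DN}, uniqueness, and the analytic implicit function theorem, it suffices to show that $L:\rH^s\to\rH^{s-1}$ is invertible at each wave. By Lemma \ref{lem:zhukovsky}, $W=\Phi_x$ has a positive minimum. So the symbols of $tL+(1-t)\p_x$, $0\le t\le1$, are uniformly elliptic. By (A3), applied to a close smooth approximant, these operators are semi-Fredholm. Hence $L$ has index zero.

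Suppose $Lf=0$, that is, $G(\eta)(af)=(Wf)'$. Let $g$ be holomorphic, with real part the harmonic extension of $af$. It is H\"older up to the boundary. Along the surface $\frac{d}{dx}\im g=-G(\eta)(af)$, so we may normalize $g=(a-iW)f$ there. On the bed, $\im g$ is a constant $c$.

The holomorphic function $1-\Phi_y-i\Phi_x$ has no zeros and equals $a-iW$ on the surface. So the quotient $g_1=g/(1-\Phi_y-i\Phi_x)$ equals $f$ on the surface, and satisfies $\im g_1-c=\Phi_x\re g_1$ on the bed. By Lemma \ref{lem:sign}, $f$ does not change sign. It has mean zero, so $f=0$.
\end{proof}

\section{Stability of traveling wave solutions}\label{sec:stability}

Throughout this section $\eta_*,\varphi\in H^{s+1/2}(\T^d)$ and $\eta_*$ is a normalized wave. Thus $a,W\in H^{s-1/2}\subset H^1\cap C^0$.

\subsection{The Rayleigh--Taylor condition implies stability}

\begin{lem}\label{lem:spectrum}
Assume $\min a>0$. If $Lf=\mu f$ for a nonzero complex $f\in\rH^{s+1/2}$, then $\re\mu<0$.
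\end{lem}

\begin{proof}
Let $g$ be the harmonic extension of $af$, and put $g_\ep=(|g|^2+\ep^2)^{1/2}$. Then $\Delta g_\ep=\re\big(\nabla(\bar g/g_\ep)\cdot\nabla g\big)\ge0$. Green's formula and \eqref{L} give
\[
\int_{\Omega_{\eta_*}}\Delta g_\ep=\re\int_{\T^d}\frac{a\bar f}{(a^2|f|^2+\ep^2)^{1/2}}\big(\di(Wf)-\mu f\big)\,dx.
\]
Since $a>0$, the right side converges as $\ep\to0$ to
\[
\int_{\T^d}\big(\di(W|f|)-\re\mu\,|f|\big)\,dx=-\re\mu\int_{\T^d}|f|\,dx.
\]
If $\re\mu\ge0$, it follows that $|g|$ is harmonic, and hence positive in the interior. The identity $\Delta|g|=|g||\nabla\arg g|^2$ then shows that $g$ has constant argument. So $f$ is a constant multiple of a nonnegative function. This contradicts $\int f=0$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:stability}(1)]
Apply (A3) to a close smooth approximant of $L$. This gives
\begin{equation}\label{garding}
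\re(Lf,f)_s\le-c_0\|f\|_{s+1/2}^2+C_0\|f\|_s^2,\qquad c_0>0.
\end{equation}
So $L$ generates an analytic semigroup on $\rH^s$ and has compact resolvent. Only finitely many eigenvalues have $\re\mu\ge-1$. By Lemma \ref{lem:spectrum} there is $c>0$ such that the semigroup of $L+c$ decays exponentially.

Let $|||f|||$ be the sum of the norms of $e^{ct}f$ in $L^\infty(\R_+;H^s)$ and $L^2(\R_+;H^{s+1/2})$. We claim that the solution of $\p_tf=Lf+g$, $f(0)=f_0$, with mean-zero data, is continuous in $H^s$ and satisfies
\begin{equation}\label{maxreg}
|||f|||\lesssim\|f_0\|_s+\|e^{ct}g\|_{L^2H^{s-1/2}}.
\end{equation}
By \eqref{garding} and the variational theory of parabolic equations \cite{LM}, this holds for the solution $f_1$ of the same problem with $L$ replaced by $L-C_0-c$. The difference $f_2=f-f_1$ solves $\p_tf_2=Lf_2+(C_0+c)f_1$ with zero initial value. The semigroup decay bounds $e^{ct}f_2$ in $L^2H^s$. The energy inequality from \eqref{garding} then gives \eqref{maxreg}.

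By \eqref{remainder},
\[
\|e^{ct}(R(f_1)-R(f_2))\|_{L^2H^{s-1/2}}\lesssim(|||f_1|||+|||f_2|||)\,|||f_1-f_2|||,
\]
and $R$ has mean zero. For small $f_0$, the contraction principle therefore gives a solution of $\p_tf=Lf+R(f)$ with $|||f|||\lesssim\|f_0\|_s$. This implies \eqref{stable}.

For uniqueness, \eqref{garding} and \eqref{remainder} show that two solutions satisfy
\[
\frac{d}{dt}\|f_1-f_2\|_s^2\lesssim\big(1+\|f_1\|_{s+1/2}^2+\|f_2\|_{s+1/2}^2\big)\|f_1-f_2\|_s^2
\]
as long as both are small in $H^s$. Gr\"onwall's lemma and continuity in time finish the proof.
\end{proof}

\subsection{Stability implies the Rayleigh--Taylor condition}

\begin{proof}[Proof of necessity in Theorem \ref{thm:stability}(1)]
Assume \eqref{stable}. Given $f_0\in\rH^s$, let $\eta_*+f^\ep$ be the solution with initial value $\eta_*+\ep f_0$. By \eqref{remainder}, $R(f^\ep)=O(\ep^2)$ in $L^2H^{s-1/2}$. So a weak limit $f$ of $f^\ep/\ep$ satisfies
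\begin{equation}\label{linsmooth}
\p_tf=Lf,\qquad f(0)=f_0,\qquad\|f\|_{L^2(\R_+;H^{s+1/2})}\le C\|f_0\|_s.
\end{equation}
By linearity the same is true for complex $f_0$.

Suppose $a(x_0)\le0$. Then $p_0=p(x_0,e_1)$ has $\re p_0\ge0$. Fix $\ep>0$. Choose a smooth $\chi$ with $\|\chi\|_0=1$, supported where $|p(x,e_1)-p_0|\le\ep$. Choose a smooth approximant $L'$ within $\ep$ of $L$ as a map $H^{s+1/2}\to H^{s-1/2}$, with symbol within $\ep$ of $p$ at $\xi=e_1$. Put $g_n=\chi e^{inx_1}$. As $n\to\infty$, for every $\rho\in\R$,
\[
\|g_n\|_\rho=(1+o(1))n^\rho,\qquad\|(L'^*-n\bar p_0)g_n\|_\rho\le(2\ep+o(1))n^{\rho+1},
\]
where the adjoint is taken in $L^2$.

Take $f_0$ to be $g_n$ minus its mean, and put $m(t)=(f(t),g_n)_{L^2}$. Then $m(0)\to1$ and $m'=np_0m+e$, where for large $n$
\[
|m|\le2n^{-s-1/2}\|f\|_{s+1/2},\qquad|e|\le4\ep n^{1/2-s}\|f\|_{s+1/2}.
\]
Since $\frac{d}{dt}|m|^2\ge-2|m||e|$ and $m\in L^2(\R_+)$, \eqref{linsmooth} gives
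\[
|m(0)|^2\le2\int_0^\infty|m||e|\,dt\le16C^2\ep\,n^{-2s}\|f_0\|_s^2.
\]
Letting $n\to\infty$ yields $1\le16C^2\ep$, which is false for small $\ep$.
\end{proof}

\begin{cor}\label{cor:speeds}
Let $\eta>-b$ be smooth with mean zero and $\p_1\eta\not\equiv0$. For each $\gamma$ it is a wave for the pressure $\varphi=-\eta+\gamma G(\eta)^{-1}\p_1\eta$. The speeds for which it is stable form a bounded open interval containing $0$.
\end{cor}

\begin{proof}
We have $q=\gamma q_1$ with $q_1$ nonconstant and independent of $\gamma$. So $a=1-\gamma\p_yq_1|_{\Sigma_\eta}$. The harmonic function $\p_yq_1$ is nonzero, vanishes on the bed, and has mean zero on horizontal tori near the bed. By the maximum principle it takes both signs on $\Sigma_\eta$.
\end{proof}

\subsection{Uniqueness under the Rayleigh--Taylor condition}

\begin{proof}[Proof of Theorem \ref{thm:stability}(2)]
Let $\eta_1,\eta_2$ be two such waves, and put $P_j=q_j-y-\varphi(x)$. The harmonic function $\p_yP_j$ is nonpositive on the surface and equals $-1$ on the bed. So $\p_yP_j<0$, and therefore $P_j>0$, in $\Omega_{\eta_j}$. Consider the harmonic function $v=q_1-q_2=P_1-P_2$ on $\Omega=\Omega_{\eta_1}\cap\Omega_{\eta_2}$. On the top of $\Omega$ it has the sign of $\eta_1-\eta_2$.

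Put $E=\{\eta_1>\eta_2\}$ and $\Phi_j=q_j+\gamma x_1$. On $E$ the field $Q=\int_{\eta_2}^{\eta_1}\nabla_x\Phi_1\,dy$ satisfies $|Q|\lesssim\eta_1-\eta_2$. Since $\Phi_j$ has zero normal derivative on $\Sigma_{\eta_j}$,
\[
\di Q=N_2\cdot\nabla\Phi_1|_{\Sigma_{\eta_2}}=N_2\cdot\nabla v|_{\Sigma_{\eta_2}}.
\]
Testing against cutoff functions of $\eta_1-\eta_2$ shows that $\int_E\di Q=0$.

Take smooth convex functions $\chi_\ep$ that vanish on $(-\infty,0]$, with $\chi_\ep'$ increasing to the indicator of $(0,\infty)$ as $\ep\to0$. Then $\Delta\chi_\ep(v)\ge0$, and
\[
\int_\Omega\Delta\chi_\ep(v)=\int_{\p\Omega}\chi_\ep'(v)\p_\nu v\longrightarrow\int_E\di Q=0.
\]
Hence $\max(v,0)$ is harmonic, so $v$ does not change sign. Neither does $\eta_1-\eta_2$, which has mean zero.
\end{proof}

\section{Nonuniqueness in higher dimensions}\label{sec:nonunique}

It suffices to treat $d=2$, since a wave can be extended as a constant in further variables. We first allow an oblique velocity and a rectangular period cell, and rescale at the end. Write $x=x_1$ and $t=kx_2\in\T$, where $1/k$ is a positive integer. There is no time variable in this section.

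\subsection{A family of planar waves}

Fix $h>0$. For small real $\ep$ put
\[
\tau=e^{-i\alpha},\qquad A=A_1\tau+A_2\tau^2,\qquad A_1=\ep,\quad A_2=-i\ep,\qquad X=1+A+\bar A.
\]
Let $u$ be the mean-zero primitive of $X-1$. As in Lemma \ref{lem:towave}, $z=\zeta+\cE_hu$ maps the strip onto a domain $\{-h<y<\eta_\ep(x)\}$. On $\beta=0$ we have $z'=X+iY$ with $Y=-T_hX$. Let $\alpha(x)$ be the inverse of $x(\alpha)$, and put $\psi_\ep(x)=\alpha(x)-x$.

With the bed at $y=-h$, and for real $\lambda,\omega$, define
\[
\cN(f)=(\p_x+\omega\p_t)(\eta_\ep+f)-G(\eta_\ep+f)(\psi_\ep+\lambda f).
\]
If $\lambda\ne0$ and $\cN(f)=0$, then $\eta_\ep+f$ is a wave with velocity $\lambda^{-1}(1,\omega/k)$. Its pressure is $\lambda^{-1}\psi_\ep-\eta_\ep$, which is real analytic and independent of $t$.

The harmonic extension of $\psi_\ep$ is $\re\zeta(z)-x$, so $\cN(0)=0$ for all values of the parameters. By the shape derivative formula, $\cL=D\cN(0)$ acts on $f(x)e^{int}$ through
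\[
\cL_nf=-G_n((\lambda-B)f)+(Wf)'+in\omega f,\qquad W-iB=\frac1{X+iY}.
\]
Here $G_n$ is the Dirichlet--Neumann operator for $\Delta-n^2k^2$. In the variable $\alpha$ we have $G_n=X^{-1}\cG_n$, where $\cG_n$ maps $g|_{\beta=0}$ to $\p_\beta g|_{\beta=0}$ for the problem $\Delta g=n^2k^2|z'|^2g$, $\p_\beta g|_{\beta=-h}=0$. The $L^2(dx)$ adjoint of $\cL_n$ is $-X^{-1}\cM_n$, where
\begin{equation}\label{M}
\cM_n=\lambda\cG_n+\frac{X\p_\alpha-Y\cG_n}{X^2+Y^2}+in\omega X.
\end{equation}
The operator $\cM_n:H^1\to L^2$ depends analytically on $(\ep,\lambda,\omega)$. Modulo compact operators it equals $(\lambda-B)|D|+W\p_\alpha$. So $\cM_n$ and $\cL_n$ are elliptic of index zero for $(\ep,\lambda)$ in a neighborhood of $0$ that does not depend on $n$.

The principal symbol of $\cL$, at frequency $\xi$ in $x$ and $1$ in $t$, is
\[
p(x,\xi)=-(\lambda-B)\sqrt{\xi^2+(1+\eta_\ep'^2)k^2}+i(W\xi+\omega).
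\]
For $(\ep,\lambda,\omega)$ near $(0,0,1)$ it is holomorphic on $|\im\xi|\le k/2$, where it differs from $i(\xi+1)$ by a small multiple of $1+|\xi|$. By Rouch\'e's theorem it has exactly one zero $\xi_*(x)$ in this strip, and $\xi_*$ is close to $-1$. Put
\[
J=\frac1{2\pi}\int_0^{2\pi}\im\xi_*(x)\,dx.
\]

\begin{lem}\label{lem:curve}
One can choose $h$, $k$ and real analytic functions $\lambda(\ep),\omega(\ep)$ on an interval $(-\ep_0,\ep_0)$, with $\lambda(0)=0$ and $\omega(0)=1$, such that the following holds. Along this curve $\cL_1$ is never invertible, and none of $\lambda$, $\omega-1$, $J$ vanishes identically.
\end{lem}

\begin{proof}
We solve $\cM_1g=0$ for $(g,\lambda,\omega)$, where $g=\sum g_j\tau^j$ and $g_1=1$. At $\ep=0$ a solution is $(\tau,0,1)$. The derivative there is
\[
(\dot g,\dot\lambda,\dot\omega)\mapsto(\p_\alpha+i)\dot g+(m\dot\lambda+i\dot\omega)\tau,\qquad m>0,
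\]
which is a real-linear isomorphism. The implicit function theorem gives the analytic curve.

The Taylor coefficients in $\ep$ of $\lambda$, $\omega$ and $J$ depend continuously on those of $\cM_1$, on $Y$, and on $k$. Let first $k\to0$ and then $h\to\infty$. Then $\cG_1$ tends to $|D|\tanh(h|D|)$ and then to $|D|$, as an operator $H^1\to L^2$, and $X+iY$ tends to $1+2A$. It therefore suffices to find a nonzero coefficient of each function in this limit. There $\cM_1g=0$ reads
\begin{equation}\label{model}
i\lambda\sum_j|j|g_j\tau^j+\frac{\sum_{j>0}jg_j\tau^j}{1+2A}+\frac{\sum_{j<0}jg_j\tau^j}{1+2\bar A}=\omega Xg.
\end{equation}
The coefficient of $\tau$ gives
\begin{equation}\label{mode1}
\frac{1+i\lambda}{\omega}=1+A_1g_0+\bar A_1g_2+A_2g_{-1}+\bar A_2g_3.
\end{equation}
We have $g_j=O(\ep)$ for $j\ne1$, so $\lambda$ and $\omega-1$ are $O(\ep^2)$. Also $g_j=O(\ep^2)$ for $j\notin\{-1,\dots,3\}$. Modulo $O(\ep^3)$, the coefficients of $\tau^{-1},1,\tau^2,\tau^3$ in \eqref{model} give
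\begin{align*}
2g_{-1}&=-\bar A_2-\bar A_1g_0,& g_0&=-\bar A_1-A_1g_{-1}-\bar A_2g_2,\\
g_2&=3A_1+\bar A_1g_3+A_2g_0,& 2g_3&=3A_2+5A_1g_2-4A_1^2.
\end{align*}
Hence, to the same order,
\begin{align*}
g_{-1}&=-\tfrac12\bar A_2+\tfrac12\bar A_1^2,& g_0&=-\bar A_1-\tfrac52A_1\bar A_2,\\
g_2&=3A_1+\tfrac12\bar A_1A_2,& g_3&=\tfrac32A_2+\tfrac{11}2A_1^2.
\end{align*}
Modulo $O(\ep^4)$, the right side of \eqref{mode1} is therefore
\[
1+2|A_1|^2+|A_2|^2+3A_1^2\bar A_2+\bar A_1^2A_2=1+3\ep^2+2i\ep^3.
\]
Thus $\omega=1-3\ep^2+O(\ep^4)$ and $\lambda=2\ep^3+O(\ep^4)$.

For $k=0$ the square root in $p$ equals $-\xi$ near $\xi=-1$. So
\[
\xi_*=-\frac{\omega(X-iY)}{1-i\lambda(X-iY)},\qquad\im\xi_*=\omega Y-2\ep^3+O(\ep^4).
\]
Since $\int Y\,dx=-\int XT_hX\,d\alpha=0$, we get $J=-2\ep^3+O(\ep^4)$.
\end{proof}

\subsection{Ellipticity in weighted spaces}

Fix $h,k$ from Lemma \ref{lem:curve} and an integer $r\ge\max(2,s)$. For small $\ep$, with $\lambda=\lambda(\ep)$ and $\omega=\omega(\ep)$, define a periodic function $\sigma(x)$ by
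\[
\sigma'=\im\xi_*-J,\qquad\min\sigma=1.
\]
Every derivative of $\sigma$ is $O(\ep)$. Put $\Theta=e^{\sigma(x)|D_t|}$. On $\T^2$, or on $\T^2\times(-1,0)$, let $H^\rho_\sigma=\Theta^{-1}H^\rho$, with norm $\|\Theta f\|_\rho$. This space embeds in $H^\rho$.

\begin{lem}\label{lem:weighted}
Let $\ep$ be sufficiently small, and fix the corresponding $\sigma$.
\begin{enumerate}
\item $\cN$ is a smooth map from a neighborhood of $0$ in $H^{r+1/2}_\sigma$ to $H^{r-1/2}_\sigma$, jointly with the parameters near $(\ep,\lambda(\ep),\omega(\ep))$.
\item If $J(\ep)\ne0$, then $\cL_n$ is invertible for all large $|n|$. Moreover $\cL:H^{r+1/2}_\sigma\to H^{r-1/2}_\sigma$ has a bounded inverse on the closed span of these modes.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The functions $e^{-2|n|\sigma}$ are bounded in $C^r$ uniformly in $n$. So the norm of $H^r_\sigma$ is equivalent to $\|e^{\sigma D_t}f\|_r+\|e^{-\sigma D_t}f\|_r$. The maps $e^{\pm\sigma D_t}$ are multiplicative, so $H^r_\sigma$ is an algebra on the three-dimensional strip.

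Conjugation by $\Theta$ replaces $\p_x$ by $\p_x-\sigma'|D_t|$. It commutes with $\p_t$, with $\p_\theta$, with traces, and with multiplication by functions independent of $t$. Hence derivatives and traces have their usual mapping properties in the weighted spaces, and $\Theta^{-1}e^{\theta|D|}\Theta$ is an extension operator that gains half a derivative.

Now repeat the proof of Proposition \ref{prop:DN} with this extension operator and $\eta_\flat=\eta_\ep$. After conjugation, the boundary value problem defining $\cS$ is an $O(\ep)$ perturbation of the flat one. So $\cS$ is bounded on $H^r_\sigma$. The series \eqref{neumann} then converges in $H^r_\sigma$ and depends smoothly on $f$ and the parameters.

(2) On modes $n\ge0$, the operator $\Theta\cL\Theta^{-1}$ agrees with the operator $\cL^\sigma$ obtained from $\cL$ by replacing $\p_x$ with $\p_x+i\sigma'\p_t$ throughout. In particular $G(\eta_\ep)$ is replaced by the Dirichlet--Neumann operator of
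\[
(\p_x+i\sigma'\p_t)^2+k^2\p_t^2+\p_y^2.
\]
For small $\ep$ this operator is strongly elliptic and its boundary value problem is uniquely solvable. By (A3), $\cL^\sigma$ is a classical operator of order one on $\T^2$.

At the frequency $(\xi,1)$ its principal symbol is $p(x,\xi+i\sigma'(x))$. This is nonzero for real $\xi$, because $\sigma'-\im\xi_*=-J\ne0$. At $(\xi,0)$ the symbol is $iW\xi-(\lambda-B)|\xi|$, which is nonzero for $\xi\neq0$. So $\cL^\sigma$ is elliptic in a conic neighborhood of $\{n\ge0\}$. A microlocal parametrix gives
\[
\|f\|_{r+1/2}\le C\|\cL^\sigma f\|_{r-1/2}+C\|f\|_{r-1/2}
\]
for all $f$ containing only modes $n\ge0$. For large $n$ the last term can be absorbed. Each $\cL_n$ has index zero, so it is invertible, with a uniform bound in the weighted norms. Negative $n$ follow by complex conjugation.
\end{proof}

\subsection{Bifurcation}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
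\emph{Step 1: removing resonances.} Consider the integers $n\ge1$ for which $\cL_n$ is noninvertible along the whole curve of Lemma \ref{lem:curve}. This set contains $1$. It is finite, by Lemma \ref{lem:weighted}(2) at any one small $\ep$ with $J(\ep)\ne0$. Let $n_0$ be its largest element. For each $n>n_0$, the analytic Fredholm theorem, applied to \eqref{M}, shows that $\cL_n$ is invertible except at a discrete set of $\ep$. So there are arbitrarily small $\ep_1$ at which $\lambda\ne0$, $J\ne0$, and $\cL_n$ is invertible for every $n>n_0$.

At $(\ep,\lambda,\omega)=(0,0,1)$ we have $\cL_n=\p_x+in$. For nearby parameters, $\cL_0$ is therefore invertible on mean-zero functions. Also $\cL_{n_0}$ has exactly one eigenvalue $\mu(\ep,\lambda,\omega)$ near $0$, and it is simple. At $\ep=0$ it equals $-m\lambda+in_0(\omega-1)$ with $m>0$. We take $\ep_1$ so small that these facts and Lemma \ref{lem:weighted} apply, and that $\p_\lambda\mu$ and $\p_\omega\mu$ are linearly independent over $\R$. By the choice of $n_0$, $\mu$ vanishes along the curve.

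\emph{Step 2: the branch.} We argue as in the Hopf bifurcation theorem \cite{CR}. Fix the weight $\sigma$ belonging to $\ep_1$. Restrict $\cN$ to real mean-zero functions of period $2\pi/n_0$ in $t$, a class that it preserves. By Step 1 and Lemma \ref{lem:weighted}, at $\ep_1$ the operator $\cL$ is Fredholm on this class. Its kernel and cokernel have real dimension two and come from the modes $\pm n_0$. Let $f_1$ be a nonzero element of the kernel, and let $w$ range over a closed complement of the kernel. The map
\[
(\rho,\ep,w,\lambda,\omega)\mapsto\rho^{-1}\cN(\rho(f_1+w))
\]
extends smoothly to $\rho=0$, and vanishes at $(0,\ep_1,0,\lambda(\ep_1),\omega(\ep_1))$. Its derivative in $(w,\lambda,\omega)$ there is
\[
\cL\dot w+\dot\lambda\,(\p_\lambda\cL)f_1+\dot\omega\,(\p_\omega\cL)f_1.
\]
Identify the cokernel with $\C$. The last two terms then project to a nonzero multiple of $\dot\lambda\,\p_\lambda\mu+\dot\omega\,\p_\omega\mu$. So the derivative is an isomorphism, and we obtain solutions $(w,\lambda,\omega)$ that depend smoothly on $(\rho,\ep)$ near $(0,\ep_1)$.

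At $\rho=0$ these satisfy $\mu=0$, so $(\lambda,\omega)=(\lambda(\ep),\omega(\ep))$. The analytic function $\omega(\ep)$ is not constant on any interval. Hence for small $\rho\ne0$ we can choose $\ep$ near $\ep_1$ so that $\omega$ is rational and $\lambda\ne0$. The function $f=\rho(f_1+w)$ then solves $\cN(f)=0$ and depends nontrivially on $t$. The translates of $\eta_\ep+f$ in $t$ form a nonconstant continuous curve of waves in $H^s$. They all have the same pressure, velocity and mean.

\emph{Step 3: normalization.} The velocity has rational direction. Choose a nonzero vector $(P,Q)\in(k^{-1}\Z)^2$ parallel to it, and put
\[
\Lambda=\begin{pmatrix}P&-Q\\Q&P\end{pmatrix},\qquad \ell=\sqrt{P^2+Q^2}.
\]
Replace $\eta$, $\varphi$ and $h$ by $\ell^{-1}\eta\circ\Lambda$, $\ell^{-1}\varphi\circ\Lambda$ and $h/\ell$. The steady equation is invariant under this similarity. The new functions are defined on $\T^2$, and the new velocity is $\gamma e_1$ with $\gamma\ne0$. A vertical translation makes the common mean zero and determines $b$.
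\end{proof}

\appendix

\section{Analytic tools}

\begin{lem}\label{lem:omit}
Let $D\subset\C$ be the open region between two disjoint continuous graphs over a line. Let $f$ be continuous on $\overline D$ and holomorphic in $D$. Assume that $f$ is invariant under a nontrivial translation preserving $D$, or that $f$ has the same finite limit at both ends of $D$. Suppose that the closures of the images of the two boundary curves lie in star-shaped sets $K_1$ and $K_2$. Then $f$ is constant, or $f(D)$ lies in the interior of $K_1\cup K_2$.
\end{lem}

\begin{proof}
Pass to the quotient annulus, or to the closed disc obtained by adding the two ends. In both cases the image of each boundary curve is a loop in $K_j$. If $w\notin K_1\cup K_2$, these loops are contractible in $\C\setminus\{w\}$, so $f$ has degree zero at $w$. A nonconstant holomorphic function has positive local degree at every point, so it omits $w$. It is also an open map.
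\end{proof}

We also use the following standard facts.

\medskip\noindent\textbf{(A1) Composition} \cite{IKT}. Let $r>3/2$, $u\in H^r(\Gamma)$ with $d=1$, $\inf(1+u')>0$, and $x=\mathrm{id}+u$. Then $x^{-1}-\mathrm{id}\in H^r$. For $0\le\rho\le r$ the map $g\mapsto g\circ x$ is bounded on $H^\rho$, with norm controlled by $\|u\|_r$ and $\inf(1+u')$. For $\rho\le1$ only the bi-Lipschitz constant of $x$ is needed. If $g\in H^{r+1}$, then $u\mapsto g\circ x$ is $C^1$ into $H^r$.

\medskip\noindent\textbf{(A2) Elliptic regularity.} Let $\rho>(d+1)/2$, and let $\cA_*\in H^\rho(\T^d\times(-1,0))$ be real, symmetric and uniformly positive definite. Given a vector field $E$, let $w\in H^1$ vanish on top and satisfy $\int(\cA_*\nabla w-E)\cdot\nabla\phi=0$ for all $\phi\in H^1$ vanishing on top. Then $\cS E=\nabla w$ defines a bounded operator on $H^\rho$. This follows from the constant coefficient case by freezing coefficients, since $H^\rho$ is an algebra of H\"older functions.

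\medskip\noindent\textbf{(A3) Pseudodifferential operators} \cite[Chapter 7]{Ta}. Consider a strongly elliptic second order operator with smooth coefficients on a smooth periodic domain, whose boundary value problem is uniquely solvable. Its Dirichlet--Neumann operator is classical of order one. The principal symbol is that of the half-space problem with frozen coefficients. If $P$ is classical of order one on $\T^d$ with principal symbol $p$, and $c>0$, then for each $s$ there is $C$ such that
\begin{align*}
|p|\ge c|\xi|&\quad\Longrightarrow\quad\|Pf\|_{s-1}\ge\tfrac c2\|f\|_s-C\|f\|_{s-1},\\
\re p\ge c|\xi|&\quad\Longrightarrow\quad\re(Pf,f)_s\ge\tfrac c2\|f\|_{s+1/2}^2-C\|f\|_s^2.
\end{align*}
The leading constants depend only on $c$. Hence both inequalities persist, with slightly smaller leading constants, under perturbations of $P$ that are small in the corresponding operator norm.

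\end{document}
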